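\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\def\tr{\operatorname{tr}}
\def\ve{\varepsilon}

\begin{document}
\title{A subquadratic bound for the diameter of $\SL_2(\F_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec1}

Throughout the paper $p$ is a prime, $q=p^n$, $G=\SL_2(\F_q)$, and $\F$ is
the algebraic closure of $\F_q$. Logarithms are taken to the base $2$, and
$$L=\log p.$$
By a generating set of a finite group we mean a set $S$ of generators with
$1\in S$ and $S=S^{-1}$. For $r\in\mathbb{N}$ we put
$$S^r=\{s_1\dots s_r:\ s_1,\dots,s_r\in S\}.$$
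The diameter of a finite group $\Gamma$, written
$\operatorname{diam}\Gamma$, is the least $r$ such that $S^r=\Gamma$ for every
generating set $S$. Equivalently, it is the largest diameter of a connected
Cayley graph of $\Gamma$. The letters $c,C$ denote positive absolute
constants which may change from line to line. The constants implied by $\ll$
and $O(\cdot)$ are also absolute.

Babai's conjecture (\cite{BS}, Conjecture 1.7) asserts that there is an
exponent $d$ such that
\begin{equation}\label{babai}
\operatorname{diam}\Gamma\ll(\log|\Gamma|)^d
\end{equation}
for all nonabelian finite simple groups $\Gamma$. The alternating groups show
that one cannot take $d<2$, and it has been suggested that $d=2$ is the truth
(see, for instance, the introduction to \cite{EMST}). We study this quadratic
form of the conjecture for the basic family $\PSL_2(\F_p)$.

For this family (\ref{babai}) was proved, with some $d$, by
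H.~Helfgott \cite{Hel}. He deduced it from a growth estimate
$|A^3|\gg|A|^{1+\delta}$, whose iteration gives $d=\log3/\log(1+\delta)$.
The growth estimate was extended to all finite fields in \cite{Din}, and to
all groups of Lie type of bounded rank in \cite{BGT} and \cite{PS}.
For $\SL_2(\F_p)$, E.~Kowalski \cite{Kow} obtained $d=3323$. M.~Rudnev and
I.~Shkredov \cite{RS} reached $\delta=1/20$ and reduced $d$ considerably;
the plain iteration of their estimate already gives $d<23$. To arrive at
$d=2$ by such an iteration one would need $\delta\geq\sqrt3-1$.

Much more is known if some primes may be discarded. Building on the work of
J.~Bourgain and A.~Gamburd \cite{BG}, E.~Breuillard and A.~Gamburd
\cite{BrG} proved that, for $p$ outside a set of primes of density zero, all
connected Cayley graphs of $\SL_2(\F_p)$ are expanders. For these primes the
diameter is $O(\log p)$. O.~Becker and E.~Breuillard \cite{BB} have recently
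extended this to bounded rank. As they explain, their method does not rule
out the exceptional primes.

We prove a bound with an exponent less than $2$ which holds for every prime.
\begin{theorem}\label{th1} Let
$$\beta=\frac23+\frac1{3\log(5/4)}=1.7020\dots$$
There is a constant $C$ such that for every prime $p$ and every
$n\in\mathbb{N}$ we have
$$\operatorname{diam}\SL_2(\F_{p^n})\leq Cn^C(\log p)^\beta.$$
\end{theorem}
\begin{corollary}\label{cor1} The groups $\PSL_2(\F_p)$ satisfy
(\ref{babai}) with $d=1.71$, and in particular with $d=2$.
\end{corollary}
Corollary \ref{cor1} follows by applying the theorem with $n=1$ to the full
preimage of a generating set.

Counting words in two generators shows that $\beta$ cannot be replaced by a
number less than $1$. The uniform expansion conjecture (see \cite{BB})
predicts the exponent $1$. We do not reach it, and we do not treat groups of
higher rank.

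The proof follows a random walk $X_k$ on $G$ rather than the sets $S^r$.
If $x,y$ are independent copies of $X_k$, then both $xy$ and $yx$ are copies
of $X_{2k}$. We show that these two products almost determine $x$ and $y$.
On the other hand, they have the same trace, and this trace has at least about
half the entropy of $x$. Together these facts give, for the Shannon entropy,
$$H(X_{2k})\geq\frac54H(X_k)-O(\log\log p)$$
until the walk has spread over about $p$ elements. This happens after
$k\ll L^{2.41}$ steps, which is still more than quadratic. But a symmetric
walk moves diffusively: by the Carne--Varopoulos inequality, the elements it
is likely to visit at time $k$ have length $O(\sqrt{k\log q})$. This brings
the exponent below $2$.

The use of traces and centralizers in growth problems goes back to
\cite{Hel}, and the comparison of entropy with displacement is classical for
infinite groups \cite{Var}. Our geometric input is the recent
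Szemer\'edi--Trotter theorem in positive characteristic, due to M.~Lewko
\cite{Lew} and, for prime fields, independently to C.~Miao and R.~Xie
\cite{MX}.

The walk is constructed in Section \ref{sec2}. Sections
\ref{sec3} and \ref{sec4} contain the geometric estimates, Section \ref{sec5}
the entropy estimates, and Section \ref{sec6} the proof of Theorem \ref{th1}.
In Sections \ref{sec2}--\ref{sec5} we fix a generating set $S$ of $G$ and
assume that $p$ exceeds a suitable absolute constant.

\section{On a pair of elements without short relations}\label{sec2}

We need two known results. The first is the uniform Tits alternative.
\begin{proposition}\label{tits} (\cite{Br}). There is a constant $N_0$ with the
following property. If $a,b\in\SL_2(\mathbb{C})$ generate a group which is
not virtually solvable, then some two words of length at most $N_0$ in
$a^{\pm1},b^{\pm1}$ freely generate a free group of rank $2$.
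\end{proposition}
The second is the arithmetic Nullstellensatz in two variables.
\begin{proposition}\label{null} (\cite{DKS}, Theorem 0.2). Let
$g,f_1,\dots,f_s\in\mathbb{Z}[\lambda,t]$ and $D\geq1$. Suppose that each $f_i$
has degree at most $D$ and coefficients of modulus at most $2^D$, and that
$g$ vanishes at all common complex zeros of the $f_i$. Then there are
integers $m\geq0$ and $e\neq0$ such that $eg^m$ belongs to the ideal
$(f_1,\dots,f_s)$ of $\mathbb{Z}[\lambda,t]$ and
$$\log|e|\leq C(g,s)D^3,$$
where $C(g,s)$ depends only on $g$ and $s$.
\end{proposition}
In \cite{DKS} the $f_i$ are nonconstant. This is no restriction: zero
polynomials can be omitted, and a nonzero constant $f_i$ can be taken as $e$.

These two kinds of results were combined in \cite{Br} and \cite{BrG} to obtain
pairs of elements without short relations. To get the exponent $1/3$ in Lemma
\ref{lem2} we start from two conjugate elements, since such a pair depends on
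only two parameters.

Consider the word
$$w_0(a,b)=\bigl[[a^{120},b^{120}],[a^{120},b^{-120}]\bigr],$$
which is nontrivial in the free group. If two matrices $a,b\in\SL_2$ have a
common eigenvector, then the inner commutators are unitriangular in the same
basis, and $w_0(a,b)=1$. Also, $w_0(a,b)=1$ whenever $a,b$ generate a virtually
solvable subgroup of $\SL_2(\mathbb{C})$. Indeed, such a subgroup has a common
eigenvector, or has an abelian subgroup of index $2$, or is a binary
tetrahedral, octahedral or icosahedral group. The exponents of the last three
groups divide $120$.

\begin{lemma}\label{lem1} There are conjugate elements $a,b\in S^C$ with
$w_0(a,b)\neq1$.
\end{lemma}
{\bf The proof of Lemma \ref{lem1}.} This is an instance of escape from
subvarieties \cite{EMO}. If inverses are written as adjugates, the entries of
$w_0(g,hgh^{-1})-1$ become fixed integer polynomials in the entries of $g$ and
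$h$. Since $\SL_2(\mathbb{Z})$ contains a free group of rank $2$ and $p$ is
large, one of these polynomials, say $F$, does not vanish identically on
$G\times G$.

Let $V$ be the space of polynomials over $\F$ of degree at most $\deg F$ in the
same eight variables. The group $G\times G$ acts on $V$, and hence on its
dual, by left translations. Let $E_r$ be the span of the functionals of
evaluation at the points of $S^r\times S^r$. Then $E_r\subset E_{r+1}$, and
$E_{r+1}$ is the sum of the translates of $E_r$ by the elements of $S\times S$.
So the sequence $E_r$ is constant from its first repetition on. Therefore, for
$r=\dim V$ the space $E_r$ contains the evaluations at all points of
$G\times G$. Thus $F(g,h)\neq0$ for some $g,h\in S^r$, and we take $a=g$,
$b=hgh^{-1}$.

\begin{lemma}\label{lem2} There are $u,v\in S^C$ such that $w(u,v)\neq1$ for
every nontrivial reduced word $w$ of length at most $cL^{1/3}$.
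\end{lemma}
{\bf The proof of Lemma \ref{lem2}.} Take $a,b$ from Lemma \ref{lem1}. They
have the same eigenvalues $\lambda_0^{\pm1}$ and no common eigenvector. Choose
a basis of $\F^2$ consisting of an eigenvector of $a$ for $\lambda_0$ and
an eigenvector of $b$ for $\lambda_0^{-1}$. After rescaling the first vector,
$a$ and $b$ become the values of
$$\mathbf a=\begin{pmatrix}\lambda&1\\0&\lambda^{-1}\end{pmatrix},\qquad
\mathbf b=\begin{pmatrix}\lambda&0\\t&\lambda^{-1}\end{pmatrix}$$
at a point $(\lambda_0,t_0)\in\F^2$. Let $\ell_0$ be the length of $w_0$, and let
$g\in\mathbb{Z}[\lambda,t]$ be an entry of
$\lambda^{\ell_0+1}(w_0(\mathbf a,\mathbf b)-1)$ with $g(\lambda_0,t_0)\neq0$.
This is one of four fixed polynomials, and it is divisible by $\lambda$.

Suppose that for each pair $(U,V)$ of words of length at most $N_0$ there is a
nontrivial reduced word $w_{U,V}$ of length at most $\ell$ such that
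$w_{U,V}(U(a,b),V(a,b))=1$. It is enough to show that $\ell\gg L^{1/3}$. Let
$f_1,\dots,f_s$ be the entries of all the matrices
$$\lambda^{N_0\ell}\bigl(w_{U,V}(U(\mathbf a,\mathbf b),
V(\mathbf a,\mathbf b))-1\bigr).$$
Here $s$ is an absolute constant. The entries of $\lambda\mathbf a^{\pm1}$ and
$\lambda\mathbf b^{\pm1}$ are zero or, up to sign, monomials of degree at most
$2$. Hence the $f_i$ are integer polynomials of degree at most $D=2N_0\ell$
with coefficients of modulus at most $2^D$. All of them vanish at
$(\lambda_0,t_0)$.

Take a common complex zero of the $f_i$. If $\lambda=0$ there, then $g=0$.
If $\lambda\neq0$, then by Proposition \ref{tits} the corresponding complex
matrices generate a virtually solvable group, and again $g=0$. So Proposition
\ref{null} gives $eg^m\in(f_1,\dots,f_s)$ with $e\neq0$ and $\log|e|\ll\ell^3$.
Evaluating at $(\lambda_0,t_0)$, we see that $p$ divides $e$. Hence
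$L\ll\ell^3$, as required.

\medskip
From now on $\mu$ is the uniform probability measure on
$\{u,u^{-1},v,v^{-1}\}$, and $\mu^k$ is its $k$-th convolution power.

We regard the $2\times2$ matrices over $\F$ as a four-dimensional vector space
and denote its projectivization by $\PP^3$. Two elements $g,h\in G$ have the
same image in $\PP^3$ if and only if $g=\pm h$. We say that $g\in G$ lies on a
line or a plane of $\PP^3$ if its image does. Every plane has the form
$$\Pi_m=\{x:\ \tr(xm)=0\},$$
where the nonzero matrix $m$ is unique up to a scalar factor.

\begin{lemma}\label{lem3} There is a positive integer $k_0\leq L^{1/3}$ such
that for every $k\geq k_0$ and every plane $\Pi$ we have
$$\mu^k(\Pi)\leq\ve:=2^{-cL^{1/3}}.$$
\end{lemma}
{\bf The proof of Lemma \ref{lem3}.} Let $k=[cL^{1/3}/40]$, where $c\leq1$ is
the constant of Lemma \ref{lem2}. We first treat the stabilizer $B\subset G$ of
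a one-dimensional subspace of $\F^2$, by an argument of the type used in
\cite{BG}. Let $W$ be the set of reduced words $w$ of length at most $2k$ with
$w(u,v)\in B$.

We claim that the words of $W$ commute in the free group. Suppose that
$z=[w_1,w_2]\neq1$ for some $w_1,w_2\in W$. For any $w\in W$ the word
$[z,wzw^{-1}]$ has length at most $40k$ and takes the value $1$ at $(u,v)$. By
Lemma \ref{lem2} it is trivial. Maximal cyclic subgroups of a free group are
malnormal, so $w$ belongs to the maximal cyclic subgroup containing $z$. Taking
$w=w_1$ and $w=w_2$ we get $z=1$, a contradiction.

Thus $W$ lies in a cyclic subgroup, and $|W|\leq4k+1$. By Kesten's theorem
\cite{Kes}, the simple random walk on the free group of rank $2$ is at any
given element at time $2k$ with probability at most $(3/4)^k$. As $\mu$ is
symmetric, for any $g\in G$ we get
$$\mu^k(gB)^2\leq\mu^{2k}(B)\leq\gamma^2,\qquad
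\gamma:=\bigl((4k+1)(3/4)^k\bigr)^{1/2}.$$
Since $Bg=g(g^{-1}Bg)$, we also have $\mu^k(Bg)\leq\gamma$.

A line through an element $g\in G$ is spanned by $g$ and $gm$ for some matrix
$m$. All elements of $G$ on this line belong to $gB$, where $B$ is the
stabilizer of the span of an eigenvector of $m$. Hence every line has
$\mu^k$-measure at most $\gamma$.

Call a plane heavy if its $\mu^k$-measure is at least $2\sqrt\gamma$. If there
were $h=\lceil\gamma^{-1/2}\rceil$ heavy planes, their union would have measure
at least $2h\sqrt\gamma-\binom h2\gamma>1$. So there are fewer than
$\gamma^{-1/2}$ of them.

Finally, fix $\Pi=\Pi_m$. We have $g^{-1}\Pi=\Pi_{mg}$. If
$\Pi_{mg}=\Pi_{mg'}$, then $mgg'^{-1}$ is proportional to $m$, so $gg'^{-1}$
preserves the kernel of a fixed nonzero row of $m$. Therefore the set of $g$
for which $g^{-1}\Pi$ is a given plane has $\mu^k$-measure at most $\gamma$.
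It follows that
$$\mu^{2k}(\Pi)=\sum_g\mu^k(g)\mu^k(g^{-1}\Pi)
\leq2\sqrt\gamma+\gamma^{-1/2}\gamma=3\sqrt\gamma.$$
Translates of planes are planes, so further convolutions preserve this bound.
It remains to take $k_0=2k$.

\section{The Szemer\'edi--Trotter theorem and its corollaries}\label{sec3}

\begin{proposition}\label{ST} (\cite{Lew}, Theorem 1). The number of
incidences between $N$ points and $M$ lines in $\F^2$ is at most
$$3(MN)^{2/3}+M+N+2MN/p.$$
\end{proposition}
The field $\F$ is infinite. Hence a generic projection, followed by a generic
choice of the line at infinity, transfers this estimate to points and lines in
$\PP^2$ and $\PP^3$. Thus, for $N\leq p$, the number of incidences in these
spaces is at most
\begin{equation}\label{inc}
3(MN)^{2/3}+3M+N.
\end{equation}
Consequently, for $r\geq2$ the number of lines containing at least $r$ of the
$N$ points is
\begin{equation}\label{rich}
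\ll\frac{N^2}{r^3}+\frac Nr.
\end{equation}
Indeed, for $r\geq6$ this follows from (\ref{inc}), and for $r<6$ there are at
most $N^2$ such lines.

The first corollary is a form of Beck's theorem \cite{Beck} for two sets.
\begin{corollary}\label{cor2} Let $P,Q\subset\PP^3$, $|P|\leq|Q|\leq p$, and
$R\geq2$. Suppose that no line contains more than $\gamma|P|$ points of $P$.
Then the number of pairs $(x,y)\in P\times Q$, $x\neq y$, for which the line
through $x$ and $y$ contains at least $R$ points of $P$ is
$$\ll(R^{-1/3}+\gamma)|P||Q|.$$
\end{corollary}
{\bf The proof of Corollary \ref{cor2}.} We may assume that $\gamma\leq1$. Let
$r=2^iR\leq\gamma|P|$, where $i\geq0$, and let $M$ be the number of lines
containing at least $r$ and fewer than $2r$ points of $P$. By (\ref{inc}),
applied to $Q$, and (\ref{rich}), applied to $P$, the number of pairs on these
lines is
\begin{align*}
&\ll r(M|Q|)^{2/3}+rM+r|Q|\\
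&\ll\frac{|P|^{4/3}|Q|^{2/3}}r+r^{1/3}(|P||Q|)^{2/3}
+\frac{|P|^2}{r^2}+|P|+r|Q|.
\end{align*}
Since $r\leq|P|\leq|Q|$, this is $\ll r^{-1/3}|P||Q|+r|Q|$. Summation over $i$
finishes the proof.

\medskip
The second corollary is obtained by the method of G.~Elekes and
Cs.~T\'oth \cite{ET}.
\begin{corollary}\label{cor3} Consider $N\leq p$ points and $M$ distinct planes
in $\PP^3$. Suppose that every line lies in at most $K$ of the planes. Then for
any $r\geq1$ the number of incidences between the points and the planes is
$$\ll Mr+\frac{N^3}{r^3}+\frac{N^2}r+\frac{KN^2}{r^2}+KNL.$$
\end{corollary}
{\bf The proof of Corollary \ref{cor3}.} Fix absolute constants $R\geq2$ and
$\gamma>0$ for which the bound of Corollary \ref{cor2} is at most $|P||Q|/4$.
Put $s_0=\max(8R,2/\gamma)$. We will show that for $s\geq s_0$ the number of our
planes containing at least $s$ and fewer than $2s$ of the points is
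\begin{equation}\label{planes}
\ll\frac{N^3}{s^4}+\frac{N^2}{s^2}+K\left(\frac{N^2}{s^3}+\frac Ns\right).
\end{equation}
This is sufficient. The planes with fewer than $s_0r$ points give $O(Mr)$
incidences, and for the other planes we multiply (\ref{planes}) by $2s$ and sum
over $s=2^is_0r\leq N$.

By (\ref{rich}), the last term of (\ref{planes}) accounts for all planes which
contain a line with at least $\gamma s$ of the points. Let $\Pi$ be one of the
remaining planes, and let $P$ be the set of the points lying on it. By Corollary
\ref{cor2} with $Q=P$, at least $|P|^2-|P|-|P|^2/4\geq|P|^2/2$ ordered pairs of
distinct points of $P$ span a line with fewer than $R$ points of $P$. Hence at
least $|P|/4$ points $y\in P$ are the first member of at least $|P|/4$ such
pairs. We call these points good for $\Pi$. A good point is joined to the other
points of $P$ by at least $s/(4R)\geq2$ distinct lines.

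Now fix $y$ and project from it to $\PP^2$. The other points are mapped onto a
set of at most $N$ points. The planes for which $y$ is good become distinct
lines, each containing at least $s/(4R)$ points of this set. By (\ref{rich}),
there are $\ll N^2/s^3+N/s$ such planes. There are $N$ choices of $y$, and each
of the remaining planes has at least $s/4$ good points. This gives the first
two terms of (\ref{planes}).

\section{Main lemmata}\label{sec4}

We begin by finding what the two products $xy$ and $yx$ say about the factors.
\begin{lemma}\label{lem4} Let $x,y\in G$ and $xy\neq\pm1$. Then the line of
$\PP^3$ through $x$ and $y^{-1}$ is determined by the pair $(xy,yx)$.
\end{lemma}
{\bf The proof of Lemma \ref{lem4}.} Put $z=xy$ and $z'=yx=x^{-1}zx$. A matrix
$w$ satisfies $zw=wz'$ if and only if $wx^{-1}$ commutes with $z$. Since $z$ is
not scalar, the matrices commuting with it are spanned by $1$ and $z^{-1}$.
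Thus the space $\{w:\ zw=wz'\}$ is spanned by $x$ and $z^{-1}x=y^{-1}$.

\medskip
Our next aim is to show that $\tr(xy)$ takes many values. In the following two
lemmata $\mathcal T\subset\F$ is a set of cardinality $T$, and $0<\eta\leq1$.

\begin{lemma}\label{lem5} Let $A,B\subset G$ be nonempty. Suppose that no plane
contains more than $\eta|B|/4$ elements of $B$, and that for each $x\in A$ there
are at least $\eta|B|/2$ elements $y\in B$ with $\tr(xy)\in\mathcal T$. Put
$K=8T/\eta$. Then every two-dimensional affine subspace of the space of
matrices contains at most $K$ elements of $A$. Moreover, $|A|\leq K^3$.
\end{lemma}
{\bf The proof of Lemma \ref{lem5}.} Let $V$ be an affine subspace of positive
dimension. The elements $y\in B$ for which the function $x\mapsto\tr(xy)$ is
constant on $V$ lie on one plane. After they are removed, each $x\in A\cap V$
still has at least $\eta|B|/4$ elements $y$ with $\tr(xy)\in\mathcal T$. By
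averaging, some function $x\mapsto\tr(xy)$ is nonconstant on $V$ and maps at
least $\eta|A\cap V|/4$ elements of $A\cap V$ into $\mathcal T$. Taking its most
popular value, we find an affine subspace $V'\subset V$ such that
\begin{equation}\label{slice}
\dim V'=\dim V-1,\qquad|A\cap V|\leq\frac K2|A\cap V'|.
\end{equation}
In particular, an affine line contains at most $K/2$ elements of $A$.

Now let $\dim V=2$. The polynomial $\det-1$ does not vanish identically on $V$.
Otherwise we could write $V=x(1+W)$, where $\det x=1$ and $W$ is a
two-dimensional linear space on which $\tr w+\det w=0$ identically. Both $\tr$
and $\det$ would then vanish on $W$. This is impossible, because $\det$ is a
nondegenerate quadratic form on the three-dimensional space of traceless
matrices.

So $A\cap V$ lies on a union of two affine lines or on an irreducible conic. In
the first case $|A\cap V|\leq K$ by the bound for lines. In the second case
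$|A\cap V'|\leq2$ in (\ref{slice}), and again $|A\cap V|\leq K$. Two more
applications of (\ref{slice}) give $|A|\leq K^3$.

\begin{lemma}\label{lem6} Let $A,B\subset G$ be nonempty sets of cardinality at
most $p$. Suppose that no plane contains more than $\eta|A|/4$ elements of $A$
or more than $\eta|B|/4$ elements of $B$. If $\tr(xy)\in\mathcal T$ for at least
$\eta|A||B|$ pairs $(x,y)\in A\times B$, then
$$T\gg\eta^2L^{-1/2}(|A||B|)^{1/4}.$$
\end{lemma}
{\bf The proof of Lemma \ref{lem6}.} As $\tr(xy)=\tr(yx)$, we may assume that
$|A|\geq|B|$. Denote
$$K=8T/\eta,\qquad U=8T/\eta^2.$$
Let $A'$ be the set of $x\in A$ such that $\tr(xy)\in\mathcal T$ for at least
$\eta|B|/2$ elements $y\in B$. At least $\eta|A||B|/2$ of the given pairs lie in
$A'\times B$. Lemma \ref{lem5} applies to $A'$ and $B$, so
\begin{equation}\label{sizeA}
|A|\leq2|A'|/\eta\leq2U^3.
\end{equation}
By the Cauchy--Schwarz inequality, the number of triples
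$(x,x',y)\in A'\times A'\times B$ satisfying
\begin{equation}\label{eqtr}
\tr(x'y)=\tr(xy)
\end{equation}
is at least $(\eta|A||B|/2)^2/(T|B|)\geq|A|^2|B|/U$. Hence we can fix $x$ for
which (\ref{eqtr}) has at least $|A||B|/U$ solutions $(x',y)\in A'\times B$.

First consider the solutions with $\det(x'-x)=0$, that is, with
$\tr(x'x^{-1})=2$. For a fixed $y\neq\pm x^{-1}$ this equation and (\ref{eqtr})
confine $x'$ to a two-dimensional affine subspace. By Lemma \ref{lem5}, the
number of solutions of this kind is at most $K|B|+2|A|$.

To each $x'\in A'$ with $\det(x'-x)\neq0$ we assign the plane $\Pi_{x'-x}$.
Equation (\ref{eqtr}) says that $y$ lies on this plane. The planes are
distinct, since $\det(x+s(x'-x))-1$ is a polynomial of degree exactly $2$ in
$s$, and so has no roots besides $0$ and $1$. The condition that $\Pi_{x'-x}$
contains a given line confines $x'$ to a two-dimensional affine subspace. Hence
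every line lies in at most $K$ of the planes.

We apply Corollary \ref{cor3} to these planes and to the image of $B$ in
$\PP^3$, each point of which has at most two preimages. Counting the solutions
of both kinds, we obtain for any $r\geq1$
$$\frac{|A||B|}U\ll|A|r+\frac{|B|^3}{r^3}+\frac{|B|^2}r
+\frac{K|B|^2}{r^2}+K|B|L.$$
Take $r=1+c|B|/U$, with $c$ so small that the term $c|A||B|/U$ can be absorbed
in the left side. Using (\ref{sizeA}) and $K\leq U$, we get
$$\frac{|A||B|}U\ll U^3+|B|UL.$$
Thus either $|A||B|\ll U^4$ or $|A|\ll U^2L$. Since $|B|\leq|A|$, in both cases
$|A||B|\ll U^4L^2$, which is the assertion of the lemma.

\section{Some inequalities for entropy}\label{sec5}

We write $H$ for the Shannon entropy and put $f(k)=H(\mu^k)$. Every element of
$G$ lies on a plane, so Lemma \ref{lem3} gives
\begin{equation}\label{start}
f(k_0)\geq\log(1/\ve)\gg L^{1/3}.
\end{equation}
Let $k_0\leq k\leq L^3$. The nonzero values of $\mu^k$ are at least $4^{-k}$.
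Hence the support of $\mu^k$ is the disjoint union of the sets
$$A_j=\{g\in G:\ 2^{-j-1}<\mu^k(g)\leq2^{-j}\},\qquad0\leq j\leq2k.$$
Note that $A_j=A_j^{-1}$. For $g\in A_j$ we write $J(g)=j$. We call an index $j$
\emph{essential} if $\mu^k(A_j)\geq L^{-10}$. The sets with inessential indices
have total measure at most $3L^{-7}$, and therefore
\begin{equation}\label{mean}
\sum_{j\text{ essential}}j\,\mu^k(A_j)\geq f(k)-2.
\end{equation}
For an essential $j$ we have
\begin{equation}\label{sizeAj}
L^{-10}2^j\leq|A_j|<2^{j+1},
\end{equation}
and, by Lemma \ref{lem3}, for every plane $\Pi$,
\begin{equation}\label{noplane}
|A_j\cap\Pi|\leq2^{j+1}\ve\leq L^{-10}|A_j|.
\end{equation}

We call an integer $k\in[k_0,L^3]$ \emph{short} if $2^{j+1}\leq p$ for all
essential $j$. For a short $k$ we have $|A_j|\leq p$ for all essential $j$, and
(\ref{mean}) shows that
\begin{equation}\label{upper}
f(k)\leq L+1.
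\end{equation}

In the next three lemmata $k$ is short, and $x,y$ are independent random
elements with distribution $\mu^k$. Under the condition $J(x)=i$, $J(y)=j$,
every pair in $A_i\times A_j$ has probability at most $4/(|A_i||A_j|)$.

\begin{lemma}\label{lem7} We have
$$H(\tr(xy))\geq\frac12f(k)-O(\log L).$$
\end{lemma}
{\bf The proof of Lemma \ref{lem7}.} Condition on $J(x)=i$, $J(y)=j$, where
$i,j$ are essential. Let
$$T_0=cL^{-5/2}(|A_i||A_j|)^{1/4},$$
and let $\mathcal T$ be the set of values taken by $\tr(xy)$ with conditional
probability greater than $1/T_0$. Then $|\mathcal T|<T_0$. Suppose that
$\mathcal T$ has conditional probability at least $4/L$. Then at least
$|A_i||A_j|/L$ pairs in $A_i\times A_j$ have the trace of their product in
$\mathcal T$. In view of (\ref{noplane}), this contradicts Lemma \ref{lem6} with
$\eta=1/L$, provided that $c$ is small.

So the conditional entropy of $\tr(xy)$ is at least $(1-4/L)\log T_0$. We have
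$\log T_0\leq L$, and by (\ref{sizeAj}) this entropy is at least
$$\log T_0-4\geq\frac{i+j}4-O(\log L).$$
Conditioning does not increase entropy on average. Averaging over the essential
$i,j$ and using (\ref{mean}) and (\ref{upper}), we obtain the lemma.

\begin{lemma}\label{lem8} We have
$$H(x,y\mid xy,yx)\ll\log L.$$
\end{lemma}
{\bf The proof of Lemma \ref{lem8}.} Let $P_j$ be the image of $A_j$ in
$\PP^3$, so that $|A_j|/2\leq|P_j|\leq|A_j|$. Put $R=L^{15}$, $i=J(x)$ and
$j=J(y)$. Let $P$ be the smaller of the sets $P_i,P_j$, with $P=P_i$ in the case
of a tie. We call the pair $(x,y)$ regular if $i$ and $j$ are essential,
$xy\neq\pm1$, and the line through $x$ and $y^{-1}$ contains fewer than $R$
points of $P$.

An inessential index occurs with probability $O(L^{-7})$, and the event
$xy=\pm1$ has probability at most $\ve$. For essential $i,j$, no line contains
more than $2L^{-10}|P|$ points of $P$, by (\ref{noplane}). Given such $i,j$, the
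image of $(x,y^{-1})$ takes each value in $P_i\times P_j$ with probability at
most $16/(|P_i||P_j|)$. Corollary \ref{cor2} now shows that $(x,y)$ is irregular
with probability $O(L^{-5})$.

Let the random variable $Z$ record $i$, $j$ and whether the pair is regular.
Then $H(Z)\ll\log L$. Suppose that $Z$, $xy$ and $yx$ are known and that the
pair is regular. By Lemma \ref{lem4}, we know the line through $x$ and $y^{-1}$.
This leaves fewer than $2R$ possibilities for $x$ if $P=P_i$, and fewer than
$2R$ possibilities for $y^{-1}$ otherwise. Either of these elements, together
with $xy$, determines the pair. For irregular pairs we use that $(x,y)$ takes
at most $16^k$ values. Thus
$$H(x,y\mid xy,yx)\leq H(Z)+\log(2R)+O(L^{-5}k)\ll\log L.$$

\begin{lemma}\label{lem9} There is an absolute constant $C_1$ such that
$$f(2k)\geq\frac54f(k)-C_1\log L.$$
\end{lemma}
{\bf The proof of Lemma \ref{lem9}.} Both $xy$ and $yx$ have distribution
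$\mu^{2k}$, and $\tau=\tr(xy)$ is a function of each of them. Therefore
$$H(xy,yx)\leq H(\tau)+H(xy\mid\tau)+H(yx\mid\tau)=2f(2k)-H(\tau).$$
On the other hand, by Lemma \ref{lem8},
$$H(xy,yx)=H(x,y)-H(x,y\mid xy,yx)\geq2f(k)-O(\log L).$$
It remains to apply Lemma \ref{lem7}.

\begin{lemma}\label{lem10} There is an integer $k\in[k_0,L^3]$ which is not short
and satisfies $k\ll L^{2\beta-1}$.
\end{lemma}
{\bf The proof of Lemma \ref{lem10}.} Let $k_i=2^ik_0$, and let $s$ be the least
index for which $k_s$ exceeds $L^3$ or is not short. If $s=0$, we take $k=k_0$.
Let $s\geq1$. By Lemma \ref{lem9}, for $i<s$ we have
$$f(k_{i+1})-4C_1\log L\geq\frac54\bigl(f(k_i)-4C_1\log L\bigr).$$
Together with (\ref{start}) and (\ref{upper}), this gives
$$(5/4)^{s-1}L^{1/3}\ll f(k_{s-1})\leq L+1.$$
Hence $(5/4)^s\ll L^{2/3}$, and
$$k_s\leq2^sL^{1/3}\ll L^{\frac13+\frac2{3\log(5/4)}}=L^{2\beta-1}.$$
Since $2\beta-1<3$ and $p$ is large, we have $k_s\leq L^3$. So $k=k_s$ is as
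required.

\section{The proof of Theorem \ref{th1}}\label{sec6}

We use two more known results. The first is the Carne--Varopoulos inequality.
\begin{proposition}\label{CV} (\cite{Car}; see also \cite{Var}). Let $\nu$ be a
symmetric probability measure on a finite group, and let $k\geq1$. If $g$ is not
a product of fewer than $r$ elements of the support of $\nu$, then
$$\nu^k(g)\leq2\exp\bigl(-r^2/(2k)\bigr).$$
\end{proposition}
The second is the growth theorem of \cite{Hel} and \cite{Din}, in the form
given in \cite{PS}.
\begin{proposition}\label{growth} (\cite{PS}, Theorem 2). There is an absolute
constant $\delta>0$ such that for any $q\geq4$ and any generating set $A$ of
$\PSL_2(\F_q)$, either $A^3=\PSL_2(\F_q)$ or $|A^3|\geq|A|^{1+\delta}$.
\end{proposition}

Let $S$ be a generating set of $G$. We may assume that $q\geq4$. Suppose that
the image of $S^r$ in $\PSL_2(\F_q)$ has at least $m\geq2$ elements. By
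Proposition \ref{growth}, the set $S^{3^ir}$ is mapped onto $\PSL_2(\F_q)$ as soon
as $(1+\delta)^i\log m\geq3\log q$. It then contains at least half of $G$. Since
$S$ generates $G$, the set $S^{3^ir+1}$ contains more than half of $G$, and so
its square is $G$. Thus
\begin{equation}\label{finish}
S^{r'}=G\quad\text{for some}\quad
r'\ll r\left(\frac{3nL}{\log m}\right)^C.
\end{equation}

Let $p_0$ be an absolute constant such that the results of Sections
\ref{sec2}--\ref{sec5} hold for $p>p_0$, and such that $\sqrt p\geq4L^{10}$ for
these $p$. There are two cases.

Case 1. $p\leq p_0$. We apply (\ref{finish}) with $r=1$ and $m=2$. This gives
$r'\ll n^C$, as required.

Case 2. $p>p_0$. Take $k$ from Lemma \ref{lem10}. For this $k$ there is an
essential index $j$ with $2^{j+1}>p$. By (\ref{sizeAj}),
$$|A_j|\geq\frac p{2L^{10}}\geq2\sqrt p,\qquad
2^{j+1}\leq2L^{10}|G|\leq q^4.$$
The second inequality shows that $\mu^k(g)>q^{-4}$ for all $g\in A_j$. By
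Proposition \ref{CV}, every element of $A_j$ is a product of
$O(\sqrt{k\log q})$ factors $u^{\pm1},v^{\pm1}$. These factors belong to $S^C$.
Therefore $A_j\subset S^r$ for some
$$r\ll\sqrt{knL}\ll\sqrt{nL^{2\beta}}=\sqrt n\,L^\beta.$$
The image of $S^r$ in $\PSL_2(\F_q)$ has at least $\sqrt p$ elements. Applying
(\ref{finish}) with $m=\sqrt p$, we obtain $S^{r'}=G$ for some
$$r'\ll\sqrt n\,(6n)^CL^\beta.$$
Theorem \ref{th1} is proved.

\end{document}
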